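# Beyond André–Oort: unlikely endomorphisms on curves in Siegel and Hilbert modular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a Hodge generic curve in $\mathcal A_g$ over $\overline{\mathbb Q}$, with $g\ge2$, all but finitely many points have a commutative, totally real endomorphism algebra of dimension at most 3. No degeneration hypothesis is needed. We also prove the Zilber–Pink conjecture for curves over $\overline{\mathbb Q}$ in Hilbert modular varieties of odd dimension, and for Hodge generic curves over $\overline{\mathbb Q}$ through a CM point of $\mathcal A_g$ when $g$ is odd.

## 1. Introduction

### Previous results

Pila and Tsimerman [PT] proved the André–Oort conjecture for $\mathcal A_2$. It is now known for $\mathcal A_g$ [Ts] and for all Shimura varieties [PST].

Call a curve *Hodge generic* if it lies in no proper special subvariety. By André–Oort, such a curve in $\mathcal A_g$, $g\ge2$, has finitely many CM points. The Zilber–Pink conjecture predicts that it has only finitely many points on special subvarieties of codimension at least 2. For $g\ge3$ these include all points with $\operatorname{End}\ne\mathbb Z$. The best results known to me are the following.

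* For curves in $\mathcal A_g$ with totally multiplicative degeneration, Daw and Orr [DO] proved large Galois orbits for unlikely endomorphisms. Together with work of Bhatta, this gives finiteness of the simple fibres with unlikely endomorphisms. Papas and Urbanik treated some other degenerations. See the survey [Da].
* Without degeneration, Daw and Papas [DP] proved finiteness of the fibres isogenous to a cube $E^3$ on certain curves in $\mathcal A_3$, assuming a Lang–Trotter conjecture.
* Papas [Pa] proved Zilber–Pink for curves in $Y(1)^3$, building on two preprints cited there as [QM] and [OAI]. I understand that Zilber–Pink for curves in $\mathcal A_2$ has also been announced by OpenAI. I have not seen those preprints, and I claim no priority for $g=2$.

### New results

Curves are irreducible and defined over $\overline{\mathbb Q}$. Endomorphisms are geometric, and $\operatorname{End}^0=\operatorname{End}\otimes\mathbb Q$.

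**Theorem A.** *Let $g\ge2$ and let $C\subset\mathcal A_g$ be a Hodge generic curve. For all but finitely many $s\in C(\overline{\mathbb Q})$, the algebra $\operatorname{End}^0(A_s)$ is a product of totally real fields and has dimension $r\le3$. Moreover, outside a finite set, if $r=3$ then its three characters occur in $\operatorname{Lie}A_s$ with multiplicities $1,1,g-2$.*

Thus only finitely many fibres have a CM factor, a repeated factor, a factor of Albert type II, III or IV, or at least four simple factors. For $g=2$, this strengthens the curve case of [PT] to the full Zilber–Pink statement.

**Theorem B.** *Let $g\ge3$ and let $C\subset\mathcal A_g$ be a Hodge generic curve. Suppose that one fibre contains a CM abelian subvariety of dimension at least 2. Then $\operatorname{End}(A_s)=\mathbb Z$ for all but finitely many $s\in C(\overline{\mathbb Q})$.*

**Theorem C.** *Let $F$ be a totally real field of degree at least 3 with no subfield of index 2, for example one of odd degree. A Hodge generic curve in a Hilbert modular variety of $F$ meets the union of all proper special subvarieties in a finite set.*

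An abelian variety of odd dimension with $\operatorname{End}=\mathbb Z$ is Hodge generic [Ri]. This gives:

**Corollary.** *For odd $g\ge3$, the full Zilber–Pink conjecture holds for every curve as in Theorem B. For odd $g\ge5$, all but finitely many simple fibres on any Hodge generic curve in $\mathcal A_g$ are Hodge generic.*

To my knowledge, Theorem A for $g\ge3$, Theorems B and C, and the Corollary are new. I do not prove Zilber–Pink for all curves in $\mathcal A_g$. The algebras of dimension 2 and 3 allowed by Theorem A remain untreated in general, as do the non-PEL special subvarieties for even $g$.

### Method

We bound the height of an exceptional point $s$ polynomially in its degree, by studying the places where $s$ is close to a fixed point $t$. Using a smooth special fibre as the centre goes back to André, Beukers, and Daw–Orr–Papas [DOP]. Pairing $s$ with a Frobenius conjugate, so as to force the pair onto a Hecke correspondence, is used in [Pa], which credits the pairing to [QM].

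The new step is to prescribe the relative position of $\operatorname{End}(A_s)$ and $\operatorname{End}(A_t)$ modulo auxiliary primes. We work on level covers instead of with G-functions. A version of the Sprindžuk–Bombieri form of Weil's decomposition theorem [Bo] shows that *every* relative position occurs. It then suffices to exhibit *one* position that is incompatible with Frobenius.

## 2. Reduction to a height bound

Fix $\overline{\mathbb Q}\subset\mathbb C$. The letter $c$ denotes positive constants independent of the varying point $s$.

We may pass to a finite cover, remove finitely many points, and change the family by an isogeny. So let $C$ be a smooth affine curve, and let $A\to C$ be a non-isotrivial principally polarized abelian scheme of dimension $g$ with level 3 structure, all over a number field $k$. The endomorphisms of $A_s$ are then defined over $k(s)$ [Si].

For Theorems A and B put $F=\mathbb Q$, and retain the given fibre in Theorem B. For Theorem C we have $g=[F:\mathbb Q]$, and $F\subset\operatorname{End}^0(A/C)$ is fixed by the Rosati involution $\dagger$. We call $b$ *symmetric* if $b^\dagger=b$ and *skew* if $b^\dagger=-b$.

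Let $(V,\omega)$ be the polarized integral first homology of one fibre. Let $G\cong\operatorname{Res}_{F/\mathbb Q}\mathrm{Sp}_{2n}$ be the centralizer of $F$ in $\mathrm{Sp}(V)$. Since $G$ is $\mathbb Q$-simple, the normality theorem [An] shows that the monodromy group $\Gamma$ is Zariski dense in $G$. In particular, $A$ has endomorphism algebra $F$ over every finite cover of $C$.

Let $D$ be the symmetric domain of $G$, so $\dim D\ge3$. Its compact dual $\check D$ is the variety of $F$-stable Lagrangians in $V_{\mathbb C}$. The closure of the image of the period map is an irreducible analytic curve $\mathcal C\subset D$. Being $\Gamma$-stable, $\mathcal C$ is Zariski dense in $\check D$.

A *marking* identifies the homology of a fibre with $V$ by parallel transport. Cover $C(\mathbb C)$ by finitely many relatively compact discs and sectors at the punctures, and mark the family over each. The resulting period maps are definable in $\mathbb R_{\mathrm{an,exp}}$, by the nilpotent orbit theorem [Sc]. These markings turn endomorphisms into integer matrices.

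Put $d(s)=[k(s):\mathbb Q]$. Let $h(s)$ be the maximum of 2 and an ample logarithmic Weil height.

**Lemma 2.1.** *On $\operatorname{End}(A_s)$, the Rosati norm $\operatorname{tr}(bb^\dagger)^{1/2}$ and the matrix norm agree up to a factor $(d(s)h(s))^c$. There is a $\mathbb Z$-basis of norm at most $(d(s)h(s))^c$.*

*Proof.* The Rosati norm is the Hilbert–Schmidt norm for the Hodge metric. On a sector with local parameter $z$, this metric and its inverse are $O(|\log|z||^c)$ in a flat frame [Sc]. Liouville's inequality gives $|\log|z(s)||\ll d(s)h(s)$. This proves the first claim.

By Masser–Wüstholz [MW, Theorem and §6], the discriminant of the Rosati form is polynomially bounded in $d(s)$ and $\max(1,h_{\rm Fal}(A_s))\ll h(s)$. The form is integral and positive definite, so a reduced basis satisfies the second claim. ∎

We next describe the non-generic fibres in Theorem C. Write $V_{\mathbb C}=\bigoplus V_i$, with one plane for each embedding $i$ of $F$. Suppose the Hodge group of $A_s$ is neither $G$ nor a torus. Its Lie algebra is reductive and defined over $\mathbb Q$, so it surjects onto every $\mathfrak{sl}(V_i)$. By Goursat's lemma it is a product of diagonally embedded copies of $\mathfrak{sl}_2$, one for each block of a Galois-stable partition of the embeddings.

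The blocks are the fibres of restriction to a proper subfield of $F$, so they have size at least 3. Write $i\sim j$ if $i,j$ lie in one block. Then:

(2.1) *The $\operatorname{Hom}(V_j,V_i)$-component of $\operatorname{End}(A_s)\otimes\mathbb C$ is spanned by an isomorphism if $i\sim j$, and is zero otherwise.*

**Theorem 2.2.** *We have $h(s)\le c\,d(s)^c$ on each of the following sets of points $s\in C(\overline{\mathbb Q})$.*

1. *$F=\mathbb Q$, and $\dagger$ is non-trivial on $\operatorname{End}^0(A_s)$.*
2. *$F=\mathbb Q$, $\dagger$ is trivial, and $r=\dim\operatorname{End}^0(A_s)\ge3$. If $r=3$, at most one character has multiplicity 1 in $\operatorname{Lie}A_s$.*
3. *The hypotheses of Theorem B hold, $\dagger$ is trivial, and $\operatorname{End}(A_s)\ne\mathbb Z$.*
4. *The hypotheses of Theorem C hold, and the Hodge group of $A_s$ is neither $G$ nor a torus.*

*Deduction of Theorems A, B and C.* If $\dagger$ is trivial, then $\operatorname{End}^0(A_s)$ is a product of totally real fields. CM points are finite in number by [Ts]. So it suffices to show that the four sets are finite.

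For a tuple $M$ of matrices, let $\check D(M)$ be the locus of $M$-stable Lagrangians. Let $s$ lie in one of the sets, with period $u$, and let $M$ be a basis of $\operatorname{End}(A_s)$. We claim that $\check D(M)$ has codimension at least 2 at $u$.

In case 4 this follows from (2.1). Otherwise, tangent vectors to $\check D$ are symmetric matrices $(\phi_{ij})$. Let $b$ be an endomorphism with eigenvalues $\mu_1,\dots,\mu_g$ on the Lagrangian $u$.

* A non-zero skew $b$ imposes $(\mu_i+\mu_j)\phi_{ij}=0$, which is at least two conditions.
* A non-scalar symmetric $b$ imposes $(\mu_i-\mu_j)\phi_{ij}=0$, which is at least $g-1$ conditions. In cases 2 and 3 we have $g\ge3$.

This proves the claim.

Now let $\mathcal Z$ be the definable set of pairs $(M,u)$ such that $M$ is a $4g^2$-tuple of real matrices, $u$ lies in the image of one of our period maps, and $\check D(M)$ contains $u$ and has codimension at least 2 there. By Theorem 2.2 and Lemma 2.1, the conjugates of $s$ over $k$ give points of $\mathcal Z$ with $\gg d(s)$ distinct values of $u$, and with $M$ integral of size at most $c\,d(s)^c$.

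We use the counting theorem of Habegger–Pila [HP, Corollary 7.2]. It says that if the points with $M$ rational of height at most $T$ give more than $c_\epsilon T^\epsilon$ values of $u$, then $\mathcal Z$ contains a continuous path with $M$ semialgebraic and $u$ non-constant. So such a path exists if $d(s)$ is large.

The $M$-component of the path lies in a complex variety $\mathcal K$ of dimension at most 1. The variety $\{(M,u):M\in\mathcal K,\ u\in\check D(M)\}$ has dimension less than $\dim\check D$ at each point of the path. Hence an uncountable subset of $\mathcal C$ lies in a proper subvariety of $\check D$. Then so does $\mathcal C$, a contradiction.

Thus $d(s)$ is bounded. So is $h(s)$, and Northcott's theorem gives finiteness. ∎

## 3. Places where $s$ is close to a centre

### 3.1 Conventions

Suppose Theorem 2.2 fails. Then one of the four sets contains a sequence of points $s$ with
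$$h(s)\to\infty,\qquad d(s)=h(s)^{o(1)}.$$
We pass to subsequences and discard finitely many terms freely. *Fixed* means independent of $s$.

Fix a *centre* $t\in C(\overline{\mathbb Q})$, to be chosen in §5. Choose a rational function $x$ whose zeros are simple, lie in $C$, and include $t$. Shrink $C$ so that $x$ is finite étale onto an open set $U\subset\mathbb A^1$ containing 0. Enlarge $k$ so that it is Galois over $\mathbb Q$ and defines these data. Spread the data out over some $\mathcal O_k[1/N]$. Put
$$\xi=x(s),\qquad h=h(\xi)\asymp h(s),\qquad K=k(s).$$

A quantity depending on $s$ is **small** if it is $O_\epsilon(h^\epsilon)$ for every $\epsilon>0$. A finite set is small if its cardinality is. A polynomial over $\overline{\mathbb Q}$ is small if its degree and the affine logarithmic height of its coefficients are. Bounds for families of objects are uniform. Thus $[K:\mathbb Q]$ is small, and so is any fixed polynomial in small quantities. We use three standard facts.

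**(S1)** Roots of a non-zero small polynomial have small height. In particular, $\xi$ is not such a root.

**(S2)** Resultants and suitably scaled factors of small polynomials are small. By Cramer's rule, a homogeneous linear system with a small number of unknowns and coefficients of small height has a basis of solutions of small height.

**(S3)** An irreducible plane curve of small degree $\delta$ with infinitely many points of small height has a small equation. To see this, interpolate at $\delta^2+1$ of the points and apply Bézout.

Let $L$ be a fixed Galois number field containing $F$ and the eigenvalues of the fixed endomorphisms of $A_t$ chosen in §5. An *auxiliary prime* is a prime $\ell$ that splits completely in $L$ and exceeds a sufficiently large fixed constant. We embed $L$ in $\mathbb Q_\ell$. By Chebotarev's theorem, there are small auxiliary primes above any small bound and outside any small set.

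Let $\Gamma_q$ be the image of $\Gamma$ modulo $q$. Strong approximation [No] gives, for distinct auxiliary primes,
$$\Gamma_\ell=G(\mathbb F_\ell)=\mathrm{Sp}_{2n}(\mathbb F_\ell)^{[F:\mathbb Q]},\qquad \Gamma_{\ell_1\ell_2}=\Gamma_{\ell_1}\times\Gamma_{\ell_2}.$$
We also use the Lang–Weil bound:

(3.1) *A polynomial of bounded degree, not identically zero on $G(\overline{\mathbb F}_\ell)$, has at most $c|\Gamma_\ell|/\ell$ zeros in $\Gamma_\ell$.*

Call an integer matrix *moderate* if its norm is at most $h^c$. By Lemma 2.1, $\operatorname{End}(A_s)$ has a moderate basis.

**Lemma 3.1.** *Let $\Phi(\gamma)$ be a fixed polynomial over $\mathcal O_L$ in the entries of $\gamma\in G$ and of some moderate matrices. Suppose $\Phi$ is not identically zero on $G$. Then for some $\gamma_0\in\Gamma$, the number $\Phi(\gamma_0)$ is a unit outside a small set of primes.*

*Proof.* By Zariski density, a fixed finite subset of $\Gamma$ detects every non-zero polynomial function of the given degree. So some $\Phi(\gamma_0)$ is a non-zero algebraic integer of norm at most $h^c$. It has $O(\log h)$ prime factors. ∎

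In §§3–4 we assume the following condition, which is checked in §5.

**(∗)** *There are a fixed $a\in\operatorname{End}(A_t)$ and a moderate $b\in\operatorname{End}(A_s)$ such that $f(\gamma)=\operatorname{tr}(a\gamma^{-1}b\gamma)$ is non-constant on $G$.*

Apply Lemma 3.1 to $f-f(1)$, and then (3.1). We obtain:

(3.2) *For auxiliary $\ell$ outside a small set, every level set of $f:\Gamma_\ell\to\mathbb F_\ell$ has at most $c|\Gamma_\ell|/\ell$ elements.*

Places $w$ are places of $\overline{\mathbb Q}$, with $|\cdot|_w$ extending a standard absolute value of $\mathbb Q$. For each $s$, our sets and functions of places are pulled back from some number field $\Omega$. We write $\int$ for the sum over the places $v$ of $\Omega$ with weights $[\Omega_v:\mathbb Q_v]/[\Omega:\mathbb Q]$. Put
$$\lambda(w)=\log^+|1/\xi|_w,\qquad \operatorname{wt}(\mathcal W)=\int_{\mathcal W}\lambda .$$
The total weight is $h$. Call $\mathcal W$ **heavy** if $\operatorname{wt}(\mathcal W)\ge h/T$ for some small $T\ge1$.

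### 3.2 Transport of torsion points

Let $q$ be a small auxiliary prime, or a product of two distinct ones. Let $C_q\to C$ be the connected $\Gamma_q$-cover whose points are the bases of $q$-torsion given by markings. It is a component of the scheme of all bases, so it is defined over a field of small degree. Put $C_1=C$.

**Lemma 3.2.** *There is a function $y$ on $C_q$, integral over $\overline{\mathbb Q}[x]$ and injective on the fibre $x=0$, whose monic minimal polynomial $Q(X,Y)$ is small and defined over a field of small degree.*

*Proof.* For $q=1$ make any fixed choice. Otherwise embed $A$ in a projective space over $C$ by a symmetric line bundle. Torsion points of $A_z$ have Weil height $O(1+h(x(z)))$, by the Silverman–Tate inequality [DGH, Theorem A.1].

On a basis $(P_1,\dots,P_{2g})$ put $y_0=\sum_j l_j(P_j)/l_0(P_j)$, where the $l_j$ are integer linear forms. We want $y_0$ to be regular and injective on $x=0$. This requires avoiding at most $q^c$ hyperplanes, so coefficients of size $q^c$ suffice.

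Then $h(y_0)\le c(h(x)+\log q)$ at all but finitely many points. Hence $\deg y_0\le c\deg x$. Apply (S3) to the points where $x$ is a root of unity. This gives a small irreducible equation between $x$ and $y_0$.

Its leading coefficient $\kappa(X)$ in the second variable is non-zero at 0, because $y_0$ is regular above 0. Normalize $\kappa(0)=1$ and take $y=\kappa(x)y_0$. ∎

The discriminant of $Q$ is non-zero at 0, and by (S1) also at $\xi$. For each zero $P$ of $x$ on $C_q$, let $y_P\in\overline{\mathbb Q}[[X]]$ be the expansion of $y$. Then $Q=\prod_P(Y-y_P)$.

The quantitative Eisenstein theorem [BB] gives a function $\rho_q\ge0$ with
$$|\text{coefficient of }X^j\text{ in }y_P|_w\le e^{(j+1)\rho_q(w)}, \tag{3.3}$$
where $\int\rho_q$ is polynomially bounded in the degree and height of $Q$. So $\int\rho_q$ is small.

If $\lambda(w)>\rho_q(w)$, these series converge $w$-adically at $\xi$ to the roots of $Q(\xi,Y)$. Let $P_w$ be the point with coordinates $(\xi,y_P(\xi))$. Then $P\mapsto P_w$ is a bijection from the fibre $x=0$ to the fibre $x=\xi$. It has two properties.

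**(T1)** *It commutes with every morphism over the $x$-line between two curves with such coordinates, wherever it is defined for both.*

Indeed, the pull-back of the second coordinate has the form $R(x,y)/R_0(x)$, with polynomials $R,R_0$ and $R_0(0)R_0(\xi)\ne0$. Evaluate the resulting identity of power series at $\xi$.

**(T2)** *At finite places outside a small set of rational primes, we may take $\rho_q=0$, and $P_w$ and $P$ have the same reduction.*

Exclude the primes dividing $qN$, and those above which $Q$ is not integral or its discriminant at 0 is not a unit. These form a small set by Lemma 3.2. At the other places, Hensel's lemma makes $y_P$ integral, so $y(P_w)\equiv y(P)$. The model of $C_q$ in the scheme of bases is étale over the $x$-line, hence normal. So $y$ is regular on it. Since $y$ separates the reduced fibre $x=0$, the claim follows.

We take $\rho_q\ge\rho_1$. The set of places *near $t$* is
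$$\mathcal N=\{w:\lambda(w)>\rho_1(w),\ t_w=s\}.$$
Let $w\in\mathcal N$ with $\lambda(w)>\rho_q(w)$. The other places of $\mathcal N$ have small weight. For $P$ above $t$, the bases $P$ and $P_w$ define an isomorphism
$$\tau_w:A_t[q]\to A_s[q],$$
which the markings identify with an element of $\Gamma_q$.

By (T1), $\tau_w$ does not depend on $P$ or $y$. Nor does it depend on the component of the scheme of bases, since $\mathrm{GL}(V/q)$ permutes the components transitively. Its formation therefore commutes with $\operatorname{Gal}(\overline{\mathbb Q}/K)$.

By (T2), at finite places of $\mathcal N$ outside a small set of primes, $A_s$ and $A_t$ have the same reduction $\bar A$, and $\tau_w$ is the identification through $\bar A[q]$. It then extends to Tate modules, giving $\tau_w\in G(\mathbb Z_\ell)$ for $\ell\mid q$.

### 3.3 Distribution of $\tau_w$

**Lemma 3.3.** *Let $\beta\in\overline{\mathbb Q}^\times$, let $m$ be small, and let $\rho\ge0$ have small integral. Suppose that for each $w\in\mathcal W$ with $\lambda(w)>\rho(w)$, the number $\beta$ is the $w$-adic value of a power series in at most two variables such that:*

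* *the arguments have absolute value at most $e^{-\lambda(w)}$;*
* *the series has order at least $m$;*
* *its coefficients of degree $j$ are bounded by $e^{(j+1)\rho(w)}$.*

*Then $m\operatorname{wt}(\mathcal W)\le h(\beta)+\text{small}$.*

*Proof.* Put $\rho^*=\rho+\log4$ at archimedean places and $\rho^*=\rho$ elsewhere. On $\mathcal W$ we have
$$m\lambda(w)\le\log^+|1/\beta|_w+(m+1)\rho^*(w).$$
This is trivial if $\lambda\le\rho^*$, and otherwise follows by summing a geometric series. Now integrate. ∎

By (3.3), the coefficient condition holds for any small family of small polynomial expressions in the variables and the series $y_P$.

**Proposition 3.4.**

1. *For $\Sigma\subset\Gamma_q$, the places with $\tau_w\in\Sigma$ have weight at most $2h|\Sigma|/|\Gamma_q|$.*
2. *For every $\tau_0\in\Gamma_q$, the set of places with $\tau_w=\tau_0$ is heavy.*
3. *Let $S$ be a small set of places of $\mathbb Q$ and let $T$ be small. The places of $\mathcal N$ above $S$ have weight at most $h/T$.*

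*Proof.* Fix $\tilde s\in C_q$ above $s$. Put $\eta=y(\tilde s)$ and $e=\deg_YQ$. For a non-empty set $\Sigma$ of zeros of $x$ on $C_q$, let $\mathcal W_\Sigma$ be the set of $w$ with $\tilde s=P_w$ for some $P\in\Sigma$. We claim that
$$\operatorname{wt}(\mathcal W_\Sigma)\le\frac{|\Sigma|+1/2}{e}\,h. \tag{3.4}$$

Let $E\ge2$ be a small integer and put $m=\lfloor eE/|\Sigma|\rfloor$. Since $e(E+1)>m|\Sigma|$, (S2) gives a small $R\ne0$ with $\deg_XR\le E$, $\deg_YR<e$ and
$$R(X,y_P(X))=O(X^m)\qquad(P\in\Sigma).$$
The resultant of $R$ and $Q$ is non-zero and small. So $\beta=R(\xi,\eta)\ne0$ by (S1).

Put $B=e\deg Q$. Since $h(\eta)\le h\deg Q+\text{small}$, we have $h(\beta)\le(E+B)h+\text{small}$. Lemma 3.3 gives
$$\operatorname{wt}(\mathcal W_\Sigma)\le\frac{|\Sigma|}{e}\cdot\frac{E+B+1}{E-1}\,h .$$
Taking $E=2e(B+2)+1$ proves (3.4).

Part 1 follows, as $e\ge|\Gamma_q|$. For part 2, apply (3.4) to the complement of one point $P$ above $t$. The places where transport is defined have weight at least $h-\text{small}$. Hence $\operatorname{wt}(\mathcal W_{\{P\}})\ge h/(3e)$.

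For part 3, take $q=\ell$ as in (3.2). Both $a$ and $b$ are defined over $K$, so $f(\tau_w)$ depends only on the place of $K$ below $w$. By (3.2) and part 1, the weight in question is at most $c|S|[K:\mathbb Q]h/\ell+\text{small}$. Choose a small $\ell>2cT|S|[K:\mathbb Q]$. ∎

By part 3, we may discard from a heavy subset of $\mathcal N$ the archimedean places and those above any small set of primes, keeping at least half its weight.

## 4. Producing a Frobenius endomorphism

Let $A'\to C'$ be one of the finitely many Galois conjugates of the family. A dash denotes the objects attached to it. Its monodromy is also Zariski dense, since density can be tested $\ell$-adically.

Let $Z\subset C\times C'$ be a closed irreducible curve over $\overline{\mathbb Q}$ dominating both factors. Call $Z$ *exceptional* if there is an isogeny $\iota:A'\to A$ over some smooth curve $Z_1$ that is finite and surjective over $Z$. Such an $\iota$ normalizes $F$, and $\iota^\dagger\iota$ is a totally positive element of $F$.

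**Lemma 4.1.** *There are only finitely many exceptional curves.*

*Proof.* We use a stabilizer argument as in [PT, §4]. Let $\Lambda$ be the stabilizer of $\mathcal C$ in the group of holomorphic automorphisms of $D$. Its Lie algebra is normalized by $\Gamma$, so it is an ideal of $\operatorname{Lie}G(\mathbb R)$. If it were non-zero, the curve $\mathcal C$ would be an orbit of a simple factor. This is impossible, because $\mathcal C$ is Zariski dense in $\check D$ and $\dim D\ge3$.

So $\Lambda$ is discrete, and it acts properly on $\mathcal C$ by isometries. By the Schwarz lemma, $\Gamma\backslash\mathcal C$ has finite area. Hence the image of $\Gamma$ has finite index in $\Lambda$. The isomorphisms $D'\to D$ taking $\mathcal C'$ to $\mathcal C$ therefore form finitely many $\Gamma$-cosets.

Fix a non-algebraic point $z'\in C'(\mathbb C)$ and a marking there. Each exceptional $Z$ contains a point $(z,z')$ and is determined by it. With markings at this point, $\iota$ induces an isomorphism $D'\to D$ taking a germ of $\mathcal C'$ into $\mathcal C$, hence $\mathcal C'$ onto $\mathcal C$. So the period of $A_z$ has finitely many possibilities modulo $\Gamma$. This leaves finitely many $z$. ∎

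Fix $(Z_1,\iota)$ for each exceptional curve and each conjugate family. Let $\mathcal V\subset F$ be the finite set of the elements $\iota^\dagger\iota$. We take auxiliary primes to be prime to $\mathcal V$.

**Lemma 4.2.** *Let $Z$ be non-exceptional and lie in $H(x,x')=0$, with $H$ irreducible of small degree $\delta$. For auxiliary $\ell$ outside a small set, the preimage of $Z$ in $C_\ell\times C'_\ell$ is irreducible.*

*Proof.* Choose a dense open $Z^\circ\subset Z$ on which $x$ is a covering of $\mathbb C$ minus a finite set. Its degree is $O(\delta)$. Let $\psi,\psi'$ be the two monodromy representations of $\pi_1(Z^\circ)$.

*Generators.* Let $\mathcal L\subset\mathbb C$ be a fixed finite union of horizontal lines containing the punctures of $U$ and $U'$. The local systems are trivial over the complementary strips and half-planes, and there are finitely many transition matrices. So a loop in $C$ or $C'$ whose image meets $\mathcal L$ at most $j$ times has monodromy of norm at most $c^{j+1}$.

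The fundamental group of a punctured plane is generated by triangles in general position. By Schreier's lemma, $\pi_1(Z^\circ)$ is generated by loops made of $O(\delta)$ lifts of their sides. On each such lift, $x$ meets $\mathcal L$ boundedly often. Also $x'$ meets $\mathcal L$ at most $O(\delta^2)$ times: for a general real line $l$, the set $\{H=0\}\cap(l\times\mathcal L)$ is finite, and the real Bézout bound applies. Hence $\psi$ and $\psi'$ have norm at most $\exp(c\delta^3)$ on a set of generators.

*Traces.* For embeddings $i,j:F\to L$ put
$$\Delta_{ij}(\gamma)=i(\operatorname{tr}_F\psi(\gamma))^2-j(\operatorname{tr}_F\psi'(\gamma))^2 .$$
Suppose some $\Delta_{ij}$ vanishes identically. Then the joint monodromy is not dense in $G\times G'$. Its Lie algebra is therefore the graph of an isomorphism of $\mathbb Q$-simple Lie algebras. Both $V_{\mathbb C}$ and $V'_{\mathbb C}$ are the sum of the standard representations of the simple factors. So the two rational local systems are isomorphic on a finite cover.

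Their space of homomorphisms is a line over $F$. By the theorem of the fixed part, it carries an $F$-linear Hodge structure of weight 0. As $F$ is totally real, this has type $(0,0)$. It therefore gives an isogeny [De, §§4.1, 4.4], which is defined over $\overline{\mathbb Q}$ by rigidity. This makes $Z$ exceptional, contrary to assumption.

So no $\Delta_{ij}$ vanishes identically. Each is a linear function of $\psi^{\otimes2}\oplus\psi'^{\otimes2}$, and the span of this representation is attained by words of bounded length in the generators. Hence each $\Delta_{ij}$ takes a non-zero value in $\mathcal O_L$ of norm at most $\exp(c\delta^3)$. Exclude the primes dividing these norms, and the primes up to $c\delta$. This is a small set.

*Goursat.* The projections of the joint image to $\Gamma_\ell$ and $\Gamma'_\ell$ have index less than $\ell$. They are therefore surjective, since these groups are generated by elements of order $\ell$.

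If the joint image were a proper subgroup of the product, it would identify a simple quotient $\mathrm{PSp}_{2n}(\mathbb F_\ell)$ of $\Gamma_\ell$ with one of $\Gamma'_\ell$. Every automorphism of this simple group is conjugation by a similitude. So some $\Delta_{ij}$ would vanish identically modulo a prime above $\ell$, which we have excluded. ∎

**Proposition 4.3.** *Let $\mathcal W\subset\mathcal N$ be heavy. After passing to a subsequence, there are a heavy set $\mathcal W'\subset\mathcal W$ of finite places, an element $\nu\in\mathcal V$, and automorphisms $\alpha_t$ of $\operatorname{End}^0(A_t)$ and $\alpha_s$ of $\operatorname{End}^0(A_s)$, with the following property.*

*For each $w\in\mathcal W'$, above $p$ say, the common reduction $\bar A$ has an endomorphism $\pi$ with $\pi^\dagger\pi=p\nu$, and conjugation by $\pi$ induces both $\alpha_t$ and $\alpha_s$.*

*Proof.* A Frobenius element at $w$ is an element of its decomposition group over $\mathbb Q$ that induces the $p$-th power map on the residue field. Its restriction to $K$ has a small number of possible values. So we may shrink $\mathcal W$, keeping it heavy, until one embedding $\sigma$ of $K$ is the restriction of a Frobenius element at every $w\in\mathcal W$.

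We may assume that $\sigma|_k$ is fixed. Extend $\sigma$ to $\overline{\mathbb Q}$, and denote $\sigma$-conjugates by dashes. Write $\operatorname{wt}(\mathcal W)\ge h/T$ with $T$ small.

For $w\in\mathcal W$ we have $|\xi'|_w=|\xi|_w$. Both $A'_{s'}$ and $A'_{t'}$ reduce to $\bar A^{(p)}$, and $a',b'$ reduce to the Frobenius twists of $a,b$. Consequently
$$\operatorname{tr}(ab\mid\bar A)=\operatorname{tr}(a'b'\mid\bar A^{(p)}). \tag{4.1}$$

Take a small auxiliary $\ell$ as in (3.2). Choose lifts $\tilde s\in C_\ell$ and $\tilde s'\in C'_\ell$, with second coordinates $\eta,\eta'$. A pair $(P,P')$ above $(t,t')$ identifies the torsion at $t$ with that at $s$, and the torsion at $t'$ with that at $s'$. Let $\Sigma$ be the set of pairs for which the resulting traces of $ab$ and $a'b'$ agree. By (3.2),
$$|\Sigma|\le c|\Gamma_\ell|^2/\ell .$$
Discard the primes excluded in (T2). By (4.1), at every remaining $w\in\mathcal W$ we have $(\tilde s,\tilde s')=(P_w,P'_w)$ for some $(P,P')\in\Sigma$. These places have weight at least $h/(2T)$. We use this construction twice, with different primes $\ell$.

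*Step 1: $(s,s')$ lies on a curve with a small equation.* Consider polynomials $R(X,X',Y,Y')$ of total degree at most $E$ in $X,X'$, and of degree less than $|\Gamma_\ell|$ in each of $Y,Y'$. Require that
$$R\bigl(X,X',y_P(X),y'_{P'}(X')\bigr)\in(X,X')^m\qquad\text{for }(P,P')\in\Sigma. \tag{4.2}$$
There are more than $|\Gamma_\ell|^2E^2/2$ unknowns and at most $|\Sigma|m^2$ conditions. So for small $E$ there is a small solution $R\ne0$ with $m=\lfloor c_1E\sqrt\ell\rfloor$, where $c_1>0$ is fixed.

Put $\beta=R(\xi,\xi',\eta,\eta')$. Choose $E$ small with $E\ge4|\Gamma_\ell|\deg Q$. Then $h(\beta)\le3Eh$. If $\beta\ne0$, Lemma 3.3 gives $mh/(2T)\le4Eh$. This is false once $\ell\ge c_2T^2$. Choose such an $\ell$. Then $\beta=0$.

The function $y$ has degree $|\Gamma_\ell|$ over $\overline{\mathbb Q}(C)$, and likewise for $y'$. So $R(x,x',y,y')$ is a non-zero function on the irreducible surface $C_\ell\times C'_\ell$. Its norm to $\overline{\mathbb Q}(x,x')$ is an iterated resultant with $Q$ and $Q'$. This is a non-zero small polynomial vanishing at $(\xi,\xi')$.

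Let $H$ be a small irreducible factor vanishing there, of degree $\delta$. By (S1), $H$ involves both variables. Let $Z\subset C\times C'$ be a component of $H(x,x')=0$ through $(s,s')$. It dominates both factors.

*Step 2: $Z$ is exceptional.* Suppose not. Choose a new small $\ell\ge c_3T$ satisfying (3.2) and Lemma 4.2. The preimage $\tilde Z$ of $Z$ is irreducible. Hence the functions $y^iy'^j$ with $0\le i,j<|\Gamma_\ell|$ are linearly independent over $\overline{\mathbb Q}(Z)$.

Take a small $E\ge\max(\delta,4|\Gamma_\ell|\deg Q)$. There are at least $\delta E/2$ monomials in $X,X'$ of degree at most $E$ that are linearly independent modulo $H$. Build $R$ from these and the $Y^iY'^j$, and impose (4.2) only modulo $H$.

The quotient $\overline{\mathbb Q}[[X,X']]/\bigl((H)+(X,X')^m\bigr)$ has dimension at most $\delta m$. So there is a solution $R\ne0$ with $m=\lfloor c_4E\ell\rfloor$. Treat the multipliers of $H$, truncated below degree $m$, as further unknowns. Then (S2) lets us take both them and $R$ small.

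Since $H(\xi,\xi')=0$, the number $\beta=R(\xi,\xi',\eta,\eta')$ is again the value of series of order at least $m$. As in Step 1, Lemma 3.3 forces $\beta=0$ if $c_3$ is large enough.

But $\varphi=R(x,x',y,y')$ is a non-zero function of small degree on $\tilde Z$. Where $x$ is a root of unity, $x'$, $y$, $y'$ and $\varphi$ all have small height. By (S3), the image of $(x,\varphi)$ has a small irreducible equation. This plane curve contains $(\xi,0)$ and is not the line $\varphi=0$. That contradicts (S1).

*Step 3: construction of $\pi$.* By Lemma 4.1 we may assume that $Z$, $Z_1$ and $\iota$ are fixed. Spread out $\iota$ and the finite map $Z_1\to C\times C'$ away from a fixed set of primes, so that the fibre over $(t,t')$ is flat. Discard those primes.

Choose $z\in Z_1$ above $(s,s')$. At each $w\in\mathcal W$ it has the same reduction as one of the finitely many points $z_0$ above $(t,t')$. On a heavy subset $\mathcal W'$, the point $z_0$ is the same. Put
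$$\alpha_t(u)=\iota_{z_0}u^\sigma\iota_{z_0}^{-1},\qquad\alpha_s(u)=\iota_zu^\sigma\iota_z^{-1}.$$
The isogenies $\iota_z$ and $\iota_{z_0}$ have the same reduction $\bar\iota:\bar A^{(p)}\to\bar A$. Take $\pi=\bar\iota\circ\mathrm{Fr}$, where $\mathrm{Fr}:\bar A\to\bar A^{(p)}$ is the relative Frobenius. The identities $\mathrm{Fr}\circ u=u^{(p)}\circ\mathrm{Fr}$ and $\mathrm{Fr}^\dagger\mathrm{Fr}=p$ give the assertions. ∎

**Lemma 4.4.** *Let $F=\mathbb Q$. Let $a\in\operatorname{End}(A_t)$ be fixed and $b\in\operatorname{End}(A_s)$ moderate, both non-zero. Suppose they are both skew, or both symmetric and traceless. Then (∗) holds. Moreover, in Proposition 4.3 we have $\alpha_t(a)=\varepsilon a$ and $\alpha_s(b)=\varepsilon b$, with the same sign $\varepsilon=\pm1$.*

*Proof.* The skew operators form a non-trivial absolutely irreducible representation of $\mathrm{Sp}_{2g}$, with non-degenerate trace pairing. So do the traceless symmetric operators. This gives (∗).

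Since $\pi^\dagger\pi$ is a rational scalar, $\alpha_t$ and $\alpha_s$ preserve $\dagger$, traces and Rosati norms. By their construction and Lemma 2.1, $\nu\alpha_t(a)$ and $\nu\alpha_s(b)$ are integral and moderate. Put
$$\Phi(\gamma)=\nu^2\bigl(\operatorname{tr}(\alpha_t(a)\gamma^{-1}\alpha_s(b)\gamma)-f(\gamma)\bigr).$$
Conjugation by $\pi$ preserves traces, so $\Phi(\tau_w)=0$ for $w\in\mathcal W'$ outside a small set of primes.

Suppose $\Phi$ is not identically zero. Then Lemma 3.1, (3.1) and Proposition 3.4 give $\operatorname{wt}(\mathcal W')\le ch/\ell$ for any small auxiliary $\ell$ outside a small set. This contradicts heaviness.

So $\Phi=0$ on $G$. Burnside's theorem gives $\alpha_t(a)\otimes\alpha_s(b)=a\otimes b$. Comparing Rosati norms finishes the proof. ∎

## 5. Proof of Theorem 2.2

In each case we choose $t,a,b$ satisfying (∗), and a position $\tau_0\in\Gamma_q$. Propositions 3.4(2) and 4.3 then give a place $w$ with $\tau_w\equiv\tau_0\pmod q$, and an endomorphism $\pi$.

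By Proposition 3.4(3), we may assume that (T2) holds at $w$, and that $p$ is unramified in $L$ and prime to $q$ and $\mathcal V$. In particular,
$$p\nu\text{ is not a square in }L. \tag{5.1}$$
We shall contradict (5.1).

For $\ell\mid q$, identify $T_\ell\bar A$ with $T_\ell A_t=V\otimes\mathbb Z_\ell$. Then $\pi$ is an automorphism of this lattice, and $b$ acts as $b_w=\tau_w^{-1}b\tau_w$.

When $F=\mathbb Q$, it suffices to prove the following.

(5.2) *On some eigenspace of $a$, the map $\pi$ is a scalar $\zeta$ with $\zeta^2=p\nu$.*

Indeed, the projector $e$ onto that eigenspace lies in $L[a]$, and endomorphisms of $\bar A$ have integer traces. So $\zeta\operatorname{rank}(e)=\operatorname{tr}(\pi e)\in L$, contradicting (5.1).

### Case 1: a skew endomorphism

Choose a moderate skew $b\ne0$ for each $s$. It is semisimple with purely imaginary eigenvalues. We may assume it has a non-zero eigenvalue of fixed multiplicity $m$ on $V_{\mathbb C}$. Let $(t,a)$ be the first pair $(s,b)$ of the sequence, and let $\mu$ be this eigenvalue of $a$. Lemma 4.4 applies.

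Take small auxiliary primes $\ell_1\ne\ell_2$ not dividing the discriminant of the squarefree part of $X\det(X-b)$, nor the same discriminant for $a$. Put $q=\ell_1\ell_2$. We use $\ell_1$ to exclude $\varepsilon=1$, and $\ell_2$ to exclude $\varepsilon=-1$.

Let $\ell$ be either prime. The eigenlattices $V_\pm\subset V\otimes\mathbb Z_\ell$ of $a$ for $\pm\mu$ are isotropic of rank $m$, and in perfect duality. Let $e_\pm$ be their projectors. By Witt's theorem, $\tau_0\bmod\ell$ can be chosen to take $V_\pm/\ell$ to any pair $M_\pm\subset A_s[\ell]$ of isotropic $m$-spaces in duality. Let $\mathsf B(u,v)=\omega(u,bv)$, a symmetric form.

**Claim.** *There is such a pair for which $\mathsf B|_{M_+}$ is non-degenerate, and the composite $S:M_+\to M_-\to M_+$ of the two blocks of $b$ is a single Jordan block with eigenvalue in $\mathbb F_\ell$.*

The blocks here refer to the decomposition $M_+\oplus M_-\oplus(M_+\oplus M_-)^\perp$.

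*Proof.* Let $\chi$ be the minimal polynomial of the chosen eigenvalue of $b$. It is even. The algebra $\mathcal R=\mathbb F_\ell[X]/\chi$ is étale, with involution $\bar X=-X$, and $X$ is a unit. The kernel of $\chi(b)$ on $A_s[\ell]$ is free of rank $m$ over $\mathcal R$. On it, $\omega=\operatorname{tr}_{\mathcal R/\mathbb F_\ell}(X\mathsf H)$ for a non-degenerate hermitian form $\mathsf H$.

Let $J=\mathbb F_\ell[z]/z^m$, and let $\langle u,v\rangle$ be the coefficient of $z^{m-1}$ in $uv$. All non-degenerate hermitian forms of rank $m$ over $\mathcal R$ are isomorphic. So the kernel is $\mathcal R\otimes J$, and $\omega$ and $\mathsf B$ are the tensor products of $\langle\,,\rangle$ with
$$\omega_0(r,r')=\operatorname{tr}(X\bar rr'),\qquad\mathsf B_0(r,r')=\operatorname{tr}(X^2\bar rr').$$

Choose $r_1=\bar r_1$ and $r_2=-\bar r_2$ such that $\beta_i=\mathsf B_0(r_i,r_i)$ and $\omega_0(r_1,r_2)$ are non-zero. This is possible for $\ell>6$, since the product of these three functions is a non-zero polynomial of degree 6. Scale so that $\omega_0(r_1,r_2)=1$. Note that $\mathsf B_0(r_1,r_2)=0$. Put
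$$M_+=r_1\otimes J,\qquad M_-=\{r_1\otimes(1+z)u+r_2\otimes u:u\in J\}.$$

These spaces are isotropic, and $\omega$ pairs them by $\langle\,,\rangle$. The form $\mathsf B$ is $\beta_1\langle u,v\rangle$ on the first and $\langle u,(\beta_1(1+z)^2+\beta_2)v\rangle$ on the second. So $S$ is multiplication by $-\beta_1(\beta_1(1+z)^2+\beta_2)$, a single Jordan block. ∎

*Excluding $\varepsilon=1$.* Use this pair at $\ell=\ell_1$, and suppose $\pi$ commutes with $a$ and $b_w$. On $V_+$, the form $\omega(u,b_wv)$ is unimodular, and $\pi$ multiplies it by $p\nu$. The operator $S=e_+b_we_-b_w|_{V_+}$ commutes with $\pi$. It is self-adjoint for this form, because $b_we_+b_we_-b_w$ is skew.

By the Claim and Nakayama's lemma, $V_+$ is a cyclic module over $\mathbb Z_\ell[S]$, a local ring with residue field $\mathbb F_\ell$. Hence $\pi|_{V_+}\in\mathbb Z_\ell[S]$. It is therefore self-adjoint, so its square is $p\nu$.

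Thus $p\nu$ is a square modulo $\ell$, and $p\nu=\zeta^2$ with $\zeta\in\mathbb Z_\ell^\times$. In the local ring we have $(\pi-\zeta)(\pi+\zeta)=0$, and one factor is a unit. So $\pi|_{V_+}=\pm\zeta$, which is (5.2).

*Excluding $\varepsilon=-1$.* Work modulo $\ell=\ell_2$. The Claim gives an isotropic $m$-space $M_1$ on which $\mathsf B$ is non-degenerate.

Since $2g\ge3$, there is $v\ne0$ with $\mathsf B(v,v)=0$. Then $v$ and $bv$ lie in a common Lagrangian. Take an $m$-space $M_2\ni v$ inside it. The form $\mathsf B|_{M_2}$ is degenerate, as $v$ lies in its radical.

By (3.1), some translate $M_3=\gamma M_1$ is in duality with both $M_1$ and $M_2$. For one of the pairs $(M_1,M_3)$ and $(M_2,M_3)$, the form $\mathsf B$ is non-degenerate on exactly one member. Use that pair at $\ell_2$.

If $\pi$ anticommuted with $a$ and $b_w$, it would exchange $V_+$ and $V_-$ and multiply the form $\omega(u,b_wv)$ by the unit $-p\nu$. This is impossible. Case 1 is proved.

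### A remark for Cases 2 and 3

*A totally real étale subalgebra of $\operatorname{End}^0(A_t)$ of dimension at least 3 has an integral traceless generator $a$ with $\operatorname{tr}a^3\ne0$.*

Indeed, for positive multiplicities $n_i$, the cubic $\sum n_iz_i^3$ in at least three variables is smooth, hence irreducible. So it does not vanish on the hyperplane $\sum n_iz_i=0$. A general rational point of that hyperplane works, after clearing denominators.

Such an $a$ is not conjugate to $-a$. So Lemma 4.4 gives $\varepsilon=1$.

### Case 2: a totally real algebra

We may assume that $r$ and the multiplicities are fixed. Let $t$ be the first term of the sequence, and choose a generator $a$ of $\operatorname{End}^0(A_t)$ as in the remark. Let $b$ be a moderate traceless generator of $\operatorname{End}^0(A_s)$. Then $\pi$ commutes with $a$ and $b_w$.

Let $V_1,\dots,V_r$ be the eigenspaces of $a$, in order of non-decreasing dimension, with projectors $e_i$. They are symplectic.

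**Claim.** *For some $\gamma\in G(\mathbb C)$, the algebra $\mathcal B$ generated by $a$ and $\gamma^{-1}b\gamma$ satisfies $e_1\mathcal Be_1=\operatorname{End}(V_1)$.*

*Proof.* First conjugate $b$ so that it has the same eigenspaces $V_i$, with distinct eigenvalues $b_i$. Take $\gamma=\exp(\theta X)$ with $X$ skew, and let $\theta\to0$. For $i\ne j$, the $(i,j)$ block of $\gamma^{-1}b\gamma$ is $\theta(b_i-b_j)X_{ij}+O(\theta^2)$.

So it suffices to choose $X$ such that products of its off-diagonal blocks, beginning and ending at $V_1$, span $\operatorname{End}(V_1)$. These blocks are arbitrary, subject to $X_{ji}=-X_{ij}^\dagger$.

Let each $X_{i1}:V_1\to V_i$ be an isometric embedding. The products $X_{1i}X_{ij}X_{j1}$, for $1<i<j$, are then independent arbitrary elements of $\operatorname{End}(V_1)$. There are three possibilities.

* If $r\ge4$, we obtain two arbitrary elements, and two suitable elements generate a matrix algebra.
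* If $r=3$ and $\dim V_1\ge4$, we obtain an arbitrary $u$ and its adjoint. Use a symplectic basis indexed by $\pm1,\pm2,\dots$. Take the skew part of $u$ diagonal with distinct entries. Take its symmetric part with non-zero $(i,j)$ entry whenever $j\ne-i$. The graph of these entries is connected, so the two parts generate $\operatorname{End}(V_1)$.
* If $r=3$ and $\dim V_1=2$, then $V_2$ and $V_3$ each contain $V_1\perp V_1$. On these subspaces take $u=X_{23}=\begin{pmatrix}u_1&1\\1&u_2\end{pmatrix}$, extended by zero. The upper left blocks of $u$ and $uu^\dagger u$ are $u_1$ and $u_1u_1^\dagger u_1+2u_1+u_2^\dagger$. These are again two arbitrary elements. ∎

Words of length at most $4g^2$ span $\mathcal B$. So the Claim asserts the non-vanishing of one of a fixed finite list of minors. Lemma 3.1 gives $\ell$ and $\tau_0$ for which that minor is an $\ell$-adic unit at $\tau_w$.

Then $\pi|_{V_1}$ commutes with all of $\operatorname{End}(V_1)$, so it is scalar. Since $V_1$ is symplectic, this scalar has square $p\nu$. This is (5.2).

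### Case 3: a centre with a CM part

Let $t$ be the given point, and let $B$ be the largest CM abelian subvariety of $A_t$. The algebra $\operatorname{End}^0(B)$ is a $\dagger$-stable factor of $\operatorname{End}^0(A_t)$. Over $\mathbb R$ it is a product of complex matrix algebras, each acting once on $H_1(B,\mathbb R)$. So there is a skew $a_0\in\operatorname{End}(A_t)$, supported on $B$, with $2\dim B$ distinct non-zero eigenvalues.

Since $\dim B\ge2$ and $g\ge3$, the unital algebra $\mathbb Q[a_0^2]$ has dimension at least 3. Choose its generator $a$ as in the remark. Let $b\ne0$ be moderate, symmetric and traceless. Then $\pi$ commutes with $a_0^2$ and $b_w$.

The element $\alpha_t(a_0)\in\operatorname{End}^0(A_t)$ commutes with $a_0^2$. On $\operatorname{Lie}A_t$, the eigenspaces of $a_0^2$ with non-zero eigenvalue are lines. Hence $\alpha_t(a_0)$ commutes with $a_0$.

Let $V_1,V_2\subset V\otimes\mathbb Z_\ell$ be eigenplanes of $a_0^2$ with distinct non-zero eigenvalues. Each is the sum of two eigenlines of $a_0$. By the previous paragraph, $\pi$ preserves each of these unordered pairs of lines.

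Some conjugate of $b$ has an invertible block $V_2\to V_1$. To see this over $\mathbb C$, move two symplectic planes on which $b$ has different eigenvalues to $V_1$ and $V_2$. Identify their sum with $V_1\otimes\mathbb C^2$, and rotate the second factor by $45^\circ$.

By Lemma 3.1, choose $\ell$ and $\tau_0$ so that this block is invertible modulo $\ell$. The group $\mathrm{SL}(V_2/\ell)$ is doubly transitive on lines. Modify $\tau_0$ by it so that, modulo $\ell$, the image of the pair of lines in $V_2$ shares exactly one line with the pair in $V_1$.

Now $\pi|_{V_1}$ preserves two pairs of lines whose reductions have exactly one common member. It fixes that member modulo $\ell$, so it swaps neither pair. It therefore fixes three distinct lines and is scalar. Since $V_1$ is symplectic, (5.2) follows.

### Case 4: Hilbert modular varieties

We may assume that the partition in (2.1) is fixed. Let $t$ be the first term of the sequence. Choose symmetric $a\in\operatorname{End}(A_t)$ and moderate symmetric $b\in\operatorname{End}(A_s)$ whose blocks $a_{ij},b_{ij}$ are invertible whenever $i\sim j$. By (2.1), this only requires avoiding boundedly many proper subspaces. Then
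$$f(\gamma)=\text{const}+2\sum_{\{i,j\}}\operatorname{tr}(a_{ij}\gamma_j^{-1}b_{ji}\gamma_i),$$
where the sum is over unordered pairs $i\ne j$ with $i\sim j$. The terms are non-zero matrix coefficients of the distinct irreducible representations $V_i\otimes V_j$. So (∗) holds.

For such $i,j$, put
$$u_{ij}=a_{ij}\gamma_j^{-1}b_{ji}\gamma_i\in\mathrm{GL}(V_i),\qquad\kappa_{ij}=\frac{(\operatorname{tr}u_{ij})^2}{\det u_{ij}}=\kappa_{ji}.$$
Varying $\gamma_j$ makes $u_{ij}$ arbitrary up to scalars. So a general $\gamma$ satisfies:

1. all the traces $\operatorname{tr}u_{ij}$ are non-zero;
2. the $\kappa_{ij}$ are distinct for distinct unordered pairs;
3. $\det[u_{ij},u_{ij'}]\ne0$ for distinct $i,j,j'$ in one block.

Lemma 3.1 gives $\ell$ and $\tau_0$ such that these conditions hold for $\gamma=\tau_w$.

The endomorphism $\pi$ normalizes $F$, because $\iota$ does. So it permutes the $V_i$, by a permutation $\varpi$ say. It also normalizes both endomorphism algebras. By (2.1), it conjugates $u_{ij}$ to a scalar multiple of $u_{\varpi i,\varpi j}$.

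By condition 2, $\varpi$ preserves every pair inside a block. Blocks have at least three elements, so $\varpi$ is the identity. By condition 1, $\pi$ then commutes with every $u_{ij}$. By condition 3, it is scalar on every $V_i$.

Thus $\pi\in F\otimes\mathbb Q_\ell$. Since $\operatorname{End}^0(\bar A)\otimes\mathbb Q_\ell$ acts faithfully on the rational Tate module, $\pi\in F$. Therefore $p\nu=\pi^\dagger\pi=\pi^2$, contradicting (5.1).

This proves Theorem 2.2, and with it Theorems A, B and C. ∎
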